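\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\cB}{\mathcal{B}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]

\title[Infinitely many solutions without smallness]{Infinitely many positive solutions for non-symmetric potentials of arbitrary size}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the problem
\[
\Delta u-(1+\delta V)u+f(u)=0,\qquad u>0,\qquad u\in H^1(\R^N),\qquad N\ge2,
\]
where $V$ vanishes at infinity and has no symmetry. Suppose that $V\le o(\log|x|/|x|)$, and that in some open cone $V$ is positive and decays more slowly than every exponential. For a class of nonlinearities containing all subcritical powers, we find infinitely many solutions for every $\delta>0$ such that the operator $-\Delta+1+\delta V$ is positive. For these potentials this removes the smallness condition of Cerami--Passaseo--Solimini and Ao--Wei. It also proves the conjecture of Wei and Yan in all dimensions. The lower bound on $V$ cannot be weakened to a fixed exponential: we give potentials with infinitely many solutions for small $\delta$ and at most one near the end of the range.
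\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the number of positive solutions of a nonlinear Schr\"odinger equation whose potential is neither symmetric nor small.

\subsection{Non-symmetric potentials of arbitrary size}

Let $N\ge2$ and $\delta>0$, and let $V$ be a continuous function on $\R^N$. The problem is
\begin{equation}\label{P}
\left\{\begin{array}{l}
\Delta u-(1+\delta V(x))u+f(u)=0\quad\mbox{in }\R^N,\\
u>0\quad\mbox{in }\R^N,\qquad u\in H^1(\R^N).
\end{array}\right.
\end{equation}
The model case is $f(u)=u^p$ with $p$ subcritical, that is, $p>1$ and $(N-2)p<N+2$. The results recalled below refer to this case unless stated otherwise.

When $V$ tends to zero from below, concentration compactness \cite{L} gives a least energy solution. When $V$ tends to zero from above there may be none. Bahri--Li \cite{BLi} and Bahri--Lions \cite{BL} found a solution at a higher level for exponentially decaying $V$.

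Wei and Yan \cite{WY} obtained infinitely many solutions for radial potentials with $\inf(1+\delta V)>0$ and
\begin{equation}\label{WY}
V(x)=\frac a{|x|^m}+O\Big(\frac1{|x|^{m+\sigma}}\Big),\qquad a>0,\quad m>1,\quad\sigma>0.
\end{equation}
They conjectured that radial symmetry is unnecessary; see \cite[Section 1]{DWY} for the statement.

Without symmetry, Cerami, Passaseo and Solimini \cite{CPS} found infinitely many solutions for small $\delta$ under the conditions
\begin{itemize}
\item[(H1)] $V(x)\to0$ as $|x|\to\infty$;
\item[(H2)] $V(x)e^{\bar\eta|x|}\to+\infty$ as $|x|\to\infty$, for some $\bar\eta\in(0,1)$.
\end{itemize}
Ao and Wei \cite{AW} extended this to every $f$ with a nondegenerate ground state, again for small $\delta$.

The results without smallness require $V$ to be very close to a radial function at infinity. Del Pino, Wei and Yao \cite{DWY} proved the Wei--Yan conjecture for $N=2$ when
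\[
\min\Big\{1,\frac{p-1}2\Big\}\,m>2,\qquad\sigma>2.
\]
He, Liu, Wang and Wu \cite{HLWW} recently treated $N\ge3$ under the same restrictions. Molle and Passaseo \cite{MP} allow any subexponential decay, provided that the oscillation of $V$ on the sphere $|x|=r$ is exponentially small in $r$.

Our aim is to reach the whole range of $\delta$ with no asymptotic symmetry. The function $\lambda_1(\delta)=\inf\operatorname{spec}(-\Delta+1+\delta V)$ is concave and $\lambda_1(0)=1$. It is therefore positive exactly on an interval $[0,\delta^*)$, and $\delta^*=\infty$ if and only if $V\ge0$. If $f>0$ on $(0,\infty)$ and $\delta\ge\delta^*$, testing \eqref{P} with the first eigenfunction shows that there is no solution.

With $F(t)=\int_0^tf$, we assume the following.
\begin{itemize}
\item[$(f_1)$] $f\in C^{1,\alpha}_{\rm loc}(\R)$ for some $\alpha>0$, and $f(t)=0$ for $t\le0$.
\item[$(f_2)$] The equation $\Delta w-w+f(w)=0$ has a positive solution $w\in H^1(\R^N)$, and the kernel of $\Delta-1+f'(w)$ is spanned by $\partial_1w,\dots,\partial_Nw$.
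\item[$(f_3)$] For $t\ge0$ we have $|f'(t)|\le C(1+t^{p-1})$ with $p$ subcritical, and $tf(t)\ge\vartheta F(t)$ with $\vartheta>2$.
\item[$(f_4)$] Every positive $H^1$ solution of the equation in $(f_2)$ is a translate of $w$.
\end{itemize}
The first two conditions are those of \cite{AW}. All four hold for subcritical powers \cite{K,NT}. The energy functionals are
\[
I(u)=\int_{\R^N}e(u),\quad e(u)=\frac{|\nabla u|^2+u^2}2-F(u),\qquad J(u)=I(u)+\frac\delta2\int_{\R^N}Vu^2 .
\]
The conditions on the potential are (H1) and
\begin{itemize}
\item[(V1)] for every $\eta>0$ there are balls of arbitrarily large radius $r$ on which $V\ge e^{-\eta r}$;
\item[(V2)] $\displaystyle\liminf_{r\to\infty}\frac r{\log r}\,\sup_{|x|\ge r}V(x)=0$.
\end{itemize}
Condition (V1) holds if, in some open cone, $V(x)e^{\eta|x|}\to+\infty$ for every $\eta>0$. Outside that cone $V$ may be negative.

\begin{theorem}\label{T1}
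Let $f$ satisfy $(f_1)$--$(f_4)$ and let $V$ satisfy {\rm(H1)}, {\rm(V1)} and {\rm(V2)}. Then \eqref{P} has infinitely many solutions for every $\delta\in(0,\delta^*)$. More precisely, there are solutions $u_n$ and integers $m_n$ such that
\[
0<J(u_n)-m_nI(w)\longrightarrow0 .
\]
\end{theorem}

\begin{corollary}
Let $f(u)=u^p$ with $p$ subcritical, let $\inf(1+\delta V)>0$, and let
\[
V(x)=a(x/|x|)\,|x|^{-m}+o(|x|^{-m})\quad\mbox{as }|x|\to\infty,
\]
where $m\ge1$ and $a\in C(S^{N-1})$ is positive somewhere. Then \eqref{P} has infinitely many solutions. In particular, the Wei--Yan conjecture holds for all $N\ge2$, all subcritical $p$, and all $m>1$, $\sigma>0$.
\end{corollary}

\subsection{Sketch of the proof of Theorem \ref{T1}}

A Palais--Smale sequence can lose energy only in integer multiples of $I(w)$. It is therefore enough to find Palais--Smale levels in intervals $(kI(w),kI(w)+\varepsilon_k]$ with $\varepsilon_k\to0$. We never need to prove compactness at these levels.

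The levels come from two families of $k$-spike functions, where $k$ is a power of $2$. In the first family the spikes lie on a common circle around a fixed subspace of codimension two. The circle has radius at least $ck\log k$, so by (V2) the energy is at most $kI(w)+\varepsilon_k$. In the second family the spikes form a widely separated cluster of nested pairs inside one of the balls of (V1), and the energy is strictly above $kI(w)$. Exactly one configuration belongs to both families, so they link modulo $2$.

Several ingredients come from earlier work. The circles and the scale $k\log k$ are those of \cite{WY}. The use of many spikes with mod $2$ topology, together with the energy drop caused by their interaction, goes back to Bahri--Coron \cite{BaC} and Bahri--Lions \cite{BL}. Maxima of spikes serve as test functions in \cite{MP}. The manifold of nested pairs is a classical cycle in configuration spaces \cite{Hu}, and the intersection property we use is related to the Borsuk--Ulam type theorem in \cite{KHA}.

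\subsection{Exponentially decaying potentials}

It is natural to ask whether (H1) and (H2) alone give infinitely many solutions for all $\delta<\delta^*$. They do not.

\begin{theorem}\label{T2}
Let $f(u)=u^p$ with $p$ subcritical. For almost every $\eta\in(0,1)$ the following holds. If $V$ is continuous, $\min V<0$, and $V(x)=e^{-\eta|x|}$ for large $|x|$, then there is $\delta_1<\delta^*<\infty$ such that \eqref{P} has at most one solution for $\delta_1<\delta<\delta^*$.
\end{theorem}

These potentials satisfy (H1), (H2) and (V2), so by \cite{AW} there are infinitely many solutions for small $\delta$. Since $\eta$ can be arbitrarily small, the words ``for every $\eta$'' in (V1) cannot be replaced by any fixed exponent.

Some questions remain open. Del Pino, Wei and Yao \cite{DWY} suggested that (H2) should replace \eqref{WY} for potentials $V\ge0$ of any size. Theorem \ref{T1} confirms this under (V1) and (V2). It does not cover exponential decay or decay slower than (V2), and the potentials in Theorem \ref{T2} change sign. Unlike \cite{AW}, we need the global conditions $(f_3)$ and $(f_4)$. Unlike \cite{DWY,HLWW,MP}, we do not describe the shape of the solutions or show that their energies are unbounded.

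\medskip

Section \ref{S2} contains the proof of Theorem \ref{T1}, and Section \ref{S3} that of Theorem \ref{T2}. We write $\|\cdot\|$ for the $H^1(\R^N)$ norm. The positive constants $c$ and $C$ may change from line to line. They do not depend on $k$ in Section \ref{S2}, or on $n$ in Section \ref{S3}.

\section{Linking of spike configurations and the proof of Theorem \ref{T1}}\label{S2}

\subsection{Preliminaries}

Fix $\delta\in(0,\delta^*)$ and write $V$ in place of $\delta V$. This does not affect (H1), (V1) or (V2). Since $V$ is bounded and $\lambda_1(\delta)>0$, there is $c_V>0$ such that
\begin{equation}\label{coer}
\int|\nabla v|^2+(1+V)v^2\ge c_V\|v\|^2\qquad\mbox{for all }v\in H^1(\R^N).
\end{equation}
The functionals $I$ and $J$ are of class $C^2$, and $I(w)>0$ by $(f_3)$. By \cite{GNN} we may take $w$ radial and strictly decreasing. Both $w(r)$ and $-w'(r)$ are asymptotic to a positive multiple of $r^{-(N-1)/2}e^{-r}$.

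\begin{lemma}\label{LPS}
If $J$ has a Palais--Smale sequence at the level $c$, then $c=J(u)+jI(w)$, where $j\ge0$ is an integer and $u$ is either zero or a solution of \eqref{P}.
\end{lemma}

\begin{proof}
The sequence is bounded, by $(f_3)$ and \eqref{coer}. We apply the splitting theorem for bounded Palais--Smale sequences (\cite{L,BC}; see \cite[Theorem 5.1]{JT} for general $f$). It gives a subsequence of the form $u+\sum_{i=1}^jv_i(\cdot-y_n^i)+o(1)$ in $H^1$, where $J'(u)=0$, the $v_i$ are nonzero critical points of $I$, and $c=J(u)+\sum_iI(v_i)$.

Nonzero critical points of $J$ or $I$ are positive, by testing with the negative part and using the strong maximum principle. Hence $I(v_i)=I(w)$ by $(f_4)$.
\end{proof}

\begin{lemma}\label{LZ}
There are an integer $\mu$, constants $r_0\ge2$, $0<d_0\le1$ and $c_0,t_0>0$, and functions $Z_1,\dots,Z_{\mu+N}\in C_c^\infty(B_{r_0})$ with the following properties. Here $w_t=w+\sum_{a=1}^\mu t_aZ_a$ for $t\in\R^\mu$.
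\begin{enumerate}
\item[(i)] $I''(w)[v,v]\ge c_0\|v\|^2$ whenever $\int vZ_a=0$ for all $a$.
\item[(ii)] $I(w_t)\le I(w)-c_0|t|^2$ for $|t|\le t_0$.
\item[(iii)] The map
\[
\Lambda(y,t)=\Big(\int\big(w_t(x-y)-w(x)\big)Z_a(x)\,dx\Big)_{1\le a\le\mu+N}
\]
has invertible differential at $(0,0)$, and it has no other zero with $|y|\le d_0$, $|t|\le t_0$.
\item[(iv)] $e(w)\ge w^2/4$ for $|x|\ge r_0$. Moreover $\|w_t-w\|_\infty\le b_0$ for $|t|\le t_0$, where $2b_0=w(d_0/4)-w(3d_0/4)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The operator $-\Delta+1-f'(w)$ has essential spectrum $[1,\infty)$. Let $\psi_1,\dots,\psi_\mu$ be orthonormal eigenfunctions spanning its negative subspace, and let $\psi_{\mu+j}=\partial_jw$. By $(f_2)$,
\[
I''(w)[v,v]+C\sum_a\Big(\int v\psi_a\Big)^2\ge c\|v\|^2\qquad\mbox{for all }v.
\]
Choose $Z_a\in C_c^\infty$ sufficiently close to $\psi_a$ in $H^1$. Then (i) holds, $I''(w)$ is negative definite on the span of $Z_1,\dots,Z_\mu$, and $D\Lambda(0,0)$ is invertible. The remaining assertions follow by taking $r_0$ large, then $d_0$ small, and then $t_0$ small.
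\end{proof}

\subsection{Spikes on a circle}

Write $x=(x',z)\in\R^2\times\R^{N-2}$, where $z$ is absent if $N=2$. Let $\mathcal M_k$ be the set of \emph{unordered} $k$-tuples $q=\{(Q_i,t_i)\}$, with $t_i\in\R^\mu$, whose points $Q_i$ are distinct and lie on a single circle $\{|x'|=s\}\times\{z\}$ with $s>0$. This is a smooth manifold of dimension $N-1+k(1+\mu)$.

Put $\rho=4r_0$ and $s_k=\frac1{40}k\log k$. For $L>s_k$, let $K\subset\mathcal M_k$ be the compact set defined by
\[
s_k\le s\le L,\qquad|z|\le L,\qquad|t_i|\le t_0,\qquad d_i:=\min_{j\ne i}|Q_i-Q_j|\ge\rho .
\]
Let $\partial K$ be the subset on which at least one of these inequalities is an equality, and let $K^\circ=K\setminus\partial K$. Define a continuous map $h:K\to H^1(\R^N)$ by
\[
h(q)=\max_iw(x-Q_i)+\sum_{i=1}^k\sum_{a=1}^\mu t_{ia}Z_a(x-Q_i).
\]

\begin{lemma}\label{Lup}
There are $c_1,C_1>0$, independent of $k$ and $L$, such that for $q\in K$,
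\[
J(h(q))\le kI(w)+\varepsilon_k(R)-c_1\sum_i\big(|t_i|^2+e^{-3d_i}\big),
\]
where $R=|Q_1|=\dots=|Q_k|$ and $\varepsilon_k(R)=C_1k\big(\sup_{|x|\ge R/2}V_++e^{-R}\big)$.
\end{lemma}

\begin{proof}
Let $\Omega_i$ be the set of points whose nearest center is $Q_i$. It contains $B_{\rho/2}(Q_i)$, and $h(q)=w_{t_i}(x-Q_i)$ on it. Hence
\[
I(h(q))=\sum_i\Big(I(w_{t_i})-\int_{\R^N\setminus\Omega_i}e(w)(x-Q_i)\,dx\Big).
\]
The complement of $\Omega_i$ contains a ball $B_1(Q_j)$ with $|Q_j-Q_i|=d_i$. By Lemma \ref{LZ}(iv), the last integral is at least $c\,w(d_i+1)^2\ge c\,e^{-3d_i}$. Lemma \ref{LZ}(ii) bounds $I(w_{t_i})$. Finally,
\[
\int Vh(q)^2\le\sum_i\int V_+(x)\,w_{t_i}(x-Q_i)^2\,dx,
\]
and we split each integral on the right at $|x-Q_i|=R/2$.
\end{proof}

Set $\bar\varepsilon_k=\varepsilon_k(s_k)$.

\begin{lemma}\label{Lbd}
There is an infinite set $\mathcal K$ of powers of $2$ along which $\bar\varepsilon_k\to0$, and such that for $k\in\mathcal K$ and $L>s_k$,
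\begin{equation}\label{upper}
J\circ h\le kI(w)+\bar\varepsilon_k\ \mbox{ on }K,\qquad J\circ h\le kI(w)+\varepsilon_k(L)\ \mbox{ on }\partial K .
\end{equation}
\end{lemma}

\begin{proof}
Let $r\to\infty$ along a sequence realizing the lower limit in (V2), and let $k$ be the least power of $2$ with $s_k\ge2r$. Then $k\le Cr/\log r$, so $\bar\varepsilon_k\to0$. The first bound in \eqref{upper} holds because $R\ge s_k$. The second holds on the faces $s=L$ and $|z|=L$, where $R\ge L$.

On the other faces, the sum in Lemma \ref{Lup} is bounded below by a positive constant independent of $k$. This is clear if $|t_i|=t_0$ or $d_i=\rho$ for some $i$. If $s=s_k$, at least half of the $k$ arcs between consecutive points have length at most $4\pi s_k/k\le\frac13\log k$, so $\sum_ie^{-3d_i}\ge\frac12$. Thus $J\circ h<kI(w)$ on these faces once $\bar\varepsilon_k$ is small.
\end{proof}

\subsection{Widely separated spikes}

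Fix a smooth function $0\le\chi\le1$, supported in $B_1$ and equal to $1$ on $B_{1/2}$. For $\mathbf P=(P_1,\dots,P_k)$ with $|P_i-P_j|\ge2\ell$, put
\[
U_{\mathbf P}=\sum_i\chi\Big(\frac{x-P_i}\ell\Big)w(x-P_i).
\]

\begin{lemma}\label{Llow}
There are $c_2,C_2,\tau_1>0$ and $\ell_0\ge\rho$, independent of $k$, with the following property. Suppose that $\ell\ge\ell_0$ and that $0<\kappa\le V\le c_2$ on all the balls $B_\ell(P_i)$. If $\|v\|\le\tau_1$ and
\begin{equation}\label{orth}
\int v(x)Z_a(x-P_i)\,dx=0\qquad\mbox{for all }i,\ a,
\end{equation}
then
\[
J(U_{\mathbf P}+v)\ge kI(w)+c_2\kappa-C_2k^2e^{-\ell}+c_2\|v\|^2 .
\]
\end{lemma}

\begin{proof}
Write $U=U_{\mathbf P}$. Choose smooth functions with $\sum_{i=0}^k\zeta_i^2=1$ and $\sum_i|\nabla\zeta_i|^2\le C\ell^{-2}$, such that for $i\ge1$ the function $\zeta_i$ equals $1$ on $B_{\ell/4}(P_i)$ and is supported in $B_{\ell/2}(P_i)$. Then
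\[
J''(U)[v,v]=\sum_{i=0}^kJ''(U)[\zeta_iv,\zeta_iv]-\int\sum_i|\nabla\zeta_i|^2v^2 .
\]
For $i\ge1$ we have $U=w(x-P_i)$ and $V\ge0$ on the support of $\zeta_i$. By Lemma \ref{LZ}(i), the $i$th term is at least $c_0\|\zeta_iv\|^2$. On the support of $\zeta_0$ we have $0\le U\le w(\ell/4)$, so $f'(U)$ is small there and \eqref{coer} applies. Since $\sum_i\|\zeta_iv\|^2\ge\|v\|^2$, for large $\ell_0$ we obtain
\[
J''(U)[v,v]\ge8c_*\|v\|^2,\qquad c_*=\min\{c_0,c_V\}/16 .
\]

For $0\le a\le w(0)$ and any $\epsilon>0$,
\[
|F(a+b)-F(a)-f(a)b-\tfrac12f'(a)b^2|\le\epsilon b^2+C_\epsilon|b|^{p+1}.
\]
Hence $J(U+v)\ge J(U)+J'(U)v+3c_*\|v\|^2$ for $\|v\|\le\tau_1$, with $\tau_1$ independent of $k$.

The summands of $U$ have disjoint supports, and each differs from a translate of $w$ by $O(e^{-\ell/2})$ in $H^1$. As $I'(w)=0$, it follows that
\[
J(U)\ge kI(w)-Cke^{-\ell}+\frac12\int VU^2
\]
and
\[
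|J'(U)v|\le\big(Cke^{-\ell/2}+\|VU\|_{L^2}\big)\|v\|\le c_*\|v\|^2+Ck^2e^{-\ell}+\frac1{2c_*}\int V^2U^2 .
\]
If $c_2\le c_*/2$, the last term is at most $\frac14\int VU^2$. Since $\int VU^2\ge\kappa\int_{B_1}w^2$, the lemma follows for small $c_2$.
\end{proof}

\subsection{The intersection property}\label{Slink}

Let $\tau=\min\{\tau_1,\frac12b_0|B_{d_0/4}|^{1/2}\}$, which does not depend on $k$. Fix $k=2^n\in\mathcal K$ so large that
\begin{equation}\label{choosek}
\bar\varepsilon_k<\min\{c_2\tau^2,\ I(w)\}.
\end{equation}

We index $k$ points by the words $i=i_1\dots i_n$ with letters $\pm1$. Let $\mathcal W$ be the set of the $k-1$ words of length less than $n$, including the empty word. Put $T=(S^{N-1})^{\mathcal W}$, and for $\omega\in T$ define
\[
y_i(\omega)=\sum_{j=1}^n4^{-j}\,i_j\,\omega_{i_1\dots i_{j-1}}\in\R^N .
\]
Then $|y_i|\le\frac13$. If $i$ and $i'$ first differ in the $j$th letter, then $|y_i-y_{i'}|\ge(2-\frac23)4^{-j}\ge k^{-2}$.

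Let $\mathcal G$ be the automorphism group of the rooted binary tree of words of length at most $n$. It has order $2^{k-1}$. An element $g$ is described by signs $(\epsilon_\nu)_{\nu\in\mathcal W}$, through $g(\nu,j)=(g\nu,\epsilon_\nu j)$. It acts on $T$ by $(g\omega)_{g\nu}=\epsilon_\nu\omega_\nu$, and then $y_{gi}(g\omega)=y_i(\omega)$. This action is free, because the points $y_i(\omega)$ are distinct.

We now place these configurations in a region where $V>0$. By (V1) there are arbitrarily large $r$ and balls of radius $4r$ on which $V\ge e^{-r/(8k^2)}$. Such a ball contains a ball $B_r(x_0)$ whose center has cylindrical coordinates $(s_0,z_0,\theta_0)$ with $s_0=|x_0'|\ge3r$. For $|y|\le\frac13$, let $\Xi(y)$ be the point with cylindrical coordinates
\[
s=s_0+ry^1,\qquad z=z_0+r(y^2,\dots,y^{N-1}),\qquad\theta=\theta_0+ry^N/s_0 .
\]
Since $\frac89\le s/s_0\le\frac{10}9$ and $|\theta-\theta_0|\le\frac19$, we have $|\Xi(y)-x_0|\le r/2$ and $|\Xi(y)-\Xi(\tilde y)|\ge\frac r2|y-\tilde y|$. Set
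\[
P_i(\omega)=\Xi(y_i(\omega)),\qquad\ell=\frac r{4k^2},\qquad U_\omega=U_{\mathbf P(\omega)}.
\]
Then $|P_i-P_j|\ge2\ell$ and $B_\ell(P_i)\subset B_r(x_0)$. On $B_r(x_0)$ we have $V\ge e^{-\ell/2}$ and $|x'|\ge2r$. Define
\begin{align*}
D&=\{U_\omega+v:\ \omega\in T,\ \|v\|\le\tau,\ v\mbox{ satisfies \eqref{orth} for }\mathbf P(\omega)\},\\
S&=\{U_\omega+v:\ \omega\in T,\ \|v\|=\tau,\ v\mbox{ satisfies \eqref{orth} for }\mathbf P(\omega)\}.
\end{align*}
For large $r$, Lemma \ref{Llow} applies with $\kappa=e^{-\ell/2}$. With $\gamma=c_2\kappa/4$, it gives
\begin{equation}\label{lower}
J\ge kI(w)+2\gamma\ \mbox{ on }D,\qquad J\ge kI(w)+c_2\tau^2\ \mbox{ on }S .
\end{equation}
We fix $r$ so large that, in addition, $2r>s_k$ and
\begin{equation}\label{close}
\Big\|\max_iw(\cdot-P_i(\omega))-U_\omega\Big\|<\tau\qquad\mbox{for all }\omega\in T.
\end{equation}
This is possible because the left side is at most $Ck^{1/2}e^{-\ell/2}$. Finally, we fix $L>|x_0|+r$ so large that $\varepsilon_k(L)\le\gamma$.

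\begin{proposition}\label{Plink}
Let $H:[0,1]\times K\to H^1(\R^N)$ be continuous, with $H(0,\cdot)=h$. Suppose that $H([0,1]\times\partial K)$ does not meet $D$ and that $H([0,1]\times K)$ does not meet $S$. Then $H(\{1\}\times K)$ meets $D$.
\end{proposition}

\begin{proof}
{\bf Step 1: a count modulo $2$.} On the relatively open set
\[
\mathcal O=\{(\lambda,q,\omega)\in[0,1]\times K^\circ\times T:\ \|H(\lambda,q)-U_\omega\|<\tau\}
\]
define
\[
\Psi(\lambda,q,\omega)=\Big(\int\big(H(\lambda,q)-U_\omega\big)Z_a(x-P_i(\omega))\,dx\Big)_{i,a}\in(\R^{\mu+N})^k .
\]
The group $\mathcal G$ acts freely on $\mathcal O$ through $\omega$, and it acts on the target by permuting the index $i$. The map $\Psi$ is equivariant. It is therefore a section of a vector bundle of rank $k(\mu+N)$ over $\mathcal O/\mathcal G$. For fixed $\lambda$ the base has the same dimension, since
\[
N-1+k(1+\mu)+(k-1)(N-1)=k(\mu+N).
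\]

The zero set of $\Psi$ is compact. Indeed, at a limit of zeros in $[0,1]\times K\times T$ we have $H(\lambda,q)\in D$. The hypotheses then give $q\in K^\circ$ and $\|H(\lambda,q)-U_\omega\|<\tau$. Hence the number of zeros modulo $2$, defined by a small transversal perturbation of the section, is the same for $\lambda=0$ and $\lambda=1$. It suffices to show that for $\lambda=0$ the zeros form one nondegenerate $\mathcal G$-orbit.

{\bf Step 2: the zeros at $\lambda=0$.} Let $(0,q,\omega)\in\mathcal O$. Each $P_i=P_i(\omega)$ lies within distance $d_0$ of some $Q_j$. Otherwise Lemma \ref{LZ}(iv) would give $U_\omega-h(q)\ge b_0$ on $B_{d_0/4}(P_i)$, and so $\|h(q)-U_\omega\|\ge2\tau$. We may therefore label the points of $q$ so that $|Q_i-P_i|\le d_0$ for all $i$.

On $B_{r_0}(P_i)$ we have $h(q)=w_{t_i}(x-Q_i)$ and $U_\omega=w(x-P_i)$. Consequently
\begin{equation}\label{Psi0}
\Psi(0,q,\omega)=\big(\Lambda(Q_i-P_i(\omega),t_i)\big)_i .
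\end{equation}
By Lemma \ref{LZ}(iii), this vanishes if and only if $Q_i=P_i(\omega)$ and $t_i=0$ for all $i$. Conversely, if the points $P_i(\omega)$ lie on one circle, then $q=\{(P_i(\omega),0)\}$ belongs to $K^\circ$, and $(0,q,\omega)\in\mathcal O$ by \eqref{close}. So the zeros correspond to those $\omega$ for which the first $N-1$ coordinates of $y_i(\omega)$ do not depend on $i$.

Consider the linear map
\begin{equation}\label{haar}
(\xi_\nu)\in\R^{\mathcal W}\longmapsto\Big(\sum_{j=1}^n4^{-j}i_j\,\xi_{i_1\dots i_{j-1}}\Big)_i\in\R^k .
\end{equation}
It sends the standard basis to nonzero, mutually orthogonal vectors, all orthogonal to $(1,\dots,1)$. Thus only $\xi=0$ has a constant image. Applying this to each of the first $N-1$ coordinates, we find that the zeros are given by $\omega_\nu=\pm e_N$ for all $\nu$. These $2^{k-1}$ points form a single $\mathcal G$-orbit.

{\bf Step 3: nondegeneracy.} Let $(\dot q,\dot\omega)$ lie in the kernel of the differential of \eqref{Psi0} at a zero. Lemma \ref{LZ}(iii) gives $\dot t_i=0$ and $\dot Q_i=\dot P_i$. Hence the first $N-1$ coordinates of $\dot y_i$ do not depend on $i$. By the property of \eqref{haar}, each $\dot\omega_\nu$ is parallel to $e_N$. It is also tangent to the sphere at $\pm e_N$, so $\dot\omega=0$. Then $\dot q=0$ as well.
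\end{proof}

\subsection{Proof of Theorem \ref{T1}}

With the choices of Section \ref{Slink}, put
\[
a=kI(w)+\gamma,\qquad b=kI(w)+\bar\varepsilon_k .
\]
Since $h(K)$ meets $D$, \eqref{upper} and \eqref{lower} give $a<b$.

Suppose that $J$ has no Palais--Smale sequence at any level in $[a,b]$. Then $\|J'\|$ is bounded away from zero on $J^{-1}([a-\epsilon,b+\epsilon])$ for some $\epsilon>0$. The pseudo-gradient flow \cite[Chapter 2]{W} gives a continuous map $\Phi:[0,1]\times H^1\to H^1$ such that
\[
\Phi(0,u)=u,\qquad J(\Phi(\lambda,u))\le J(u),\qquad J(\Phi(1,u))\le a\ \mbox{ if }J(u)\le b .
\]
By \eqref{upper}, \eqref{choosek} and \eqref{lower}, the map $H(\lambda,q)=\Phi(\lambda,h(q))$ satisfies the hypotheses of Proposition \ref{Plink}. But $J(H(1,q))\le a<\inf_DJ$ for every $q\in K$, which is a contradiction.

Hence there is a Palais--Smale level $c\in(kI(w),kI(w)+\bar\varepsilon_k]$. By \eqref{choosek}, it is not an integer multiple of $I(w)$. Lemma \ref{LPS} therefore gives a solution $u$ of \eqref{P} and an integer $j$ with
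\[
0<J(u)-(k-j)I(w)\le\bar\varepsilon_k .
\]
Letting $k\to\infty$ in $\mathcal K$, we obtain solutions whose energies take infinitely many values modulo $I(w)$. \qed

\section{Exponential tails and the proof of Theorem \ref{T2}}\label{S3}

For $\delta$ near $\delta^*$, a solution must be small on a large ball. We show that spikes cannot be in equilibrium outside that ball, however many there are.

We first define the exceptional exponents. For $k\ge2$ and a nonempty set $\Gamma$ of two-element subsets of $\{1,\dots,k\}$, consider the smooth function
\begin{equation}\label{stress}
(x,b)\longmapsto\sum_{\{i,j\}\in\Gamma}b_{ij}|x_i-x_j|^2\quad\mbox{on }(S^{N-1})^k\times\Big\{b\in\R^\Gamma:\sum b_{ij}=1\Big\}.
\end{equation}
There are countably many such functions. By Sard's theorem, for almost every $\eta\in(0,1)$ the number $\eta^2$ is not a critical value of any of them. Fix such an $\eta$, and let $V$ be as in Theorem \ref{T2}.

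\subsection{A priori estimates and blow-down sets}

Let $\delta_n\uparrow\delta^*$, and let $u_n$ solve \eqref{P} with $\delta=\delta_n$. Define $u_*>0$ by $pu_*^{p-1}=\frac12$, and set
\[
\cB_n=\{u_n\ge u_*\},\qquad d_n(x)=\dist(x,\cB_n\cup\{0\}).
\]
The set $\cB_n$ is compact, since $u_n$ tends to zero at infinity.

\begin{lemma}\label{Lapr}
The functions $u_n$ and $\nabla u_n$ are uniformly bounded, and $u_n\to0$ locally uniformly. Moreover, for every $\beta<1$ and for some $\gamma>0$,
\begin{equation}\label{decay}
u_n\le C_\beta e^{-\beta d_n},\qquad u_n^p+|V|u_n\le Ce^{-(1+\gamma)d_n}.
\end{equation}
\end{lemma}

\begin{proof}
If $\max u_n$ were unbounded, rescaling at a maximum point would give a bounded positive solution of $\Delta U+U^p=0$ in $\R^N$. There is no such solution, by \cite{GS} for $N\ge3$ and by Liouville's theorem for superharmonic functions for $N=2$. The gradient bound follows from elliptic estimates.

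Let $\varphi>0$ be the eigenfunction of $-\Delta+1+\delta^*V$ with eigenvalue $0$. Then
\[
\int u_n^p\varphi=(\delta_n-\delta^*)\int Vu_n\varphi\longrightarrow0,
\]
so $u_n\to0$ locally uniformly.

Where $d_n\ge C$ we have $V\ge0$, and hence $\Delta u_n\ge\frac12u_n$. Comparison with a radial solution in the ball of center $x$ and radius $d_n(x)-C$ gives $u_n\le Ce^{-d_n/2}$. Therefore, for $\beta<\beta'<1$, we have $\Delta u_n\ge\beta'^2u_n$ where $d_n\ge C_\beta$. A second comparison gives the first bound in \eqref{decay}. The second bound follows because $p>1$ and $|V|\le Ce^{-\eta d_n}$.
\end{proof}

Our main goal is the following statement.

\begin{proposition}\label{Pempty}
The set $\cB_n$ is empty for large $n$.
\end{proposition}

Suppose that this fails. Passing to a subsequence, we may assume that all $\cB_n$ are nonempty. Then $R_n=\dist(0,\cB_n)\to\infty$.

Given scales $s_n\ge R_n$, the sets $s_n^{-1}\cB_n$ converge along a subsequence, in the sense of Kuratowski, to a closed set $A$. We call $A$ a \emph{blow-down set} and put
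\[
A_0=A\cup\{0\},\qquad\ell(q)=\dist(q,A\setminus\{q\})\in[0,\infty]\quad\mbox{for }q\in A.
\]
We usually omit the index $n$. Uniformly for bounded $\xi$, we have $d(s\xi)=s\dist(\xi,A_0)+o(s)$, and so
\begin{equation}\label{rate}
u(s\xi)\le e^{-s\dist(\xi,A_0)+o(s)} .
\end{equation}

\subsection{Moving planes}

The next lemma uses moving planes \cite{GNN} in a quantitative form based on the Harnack inequality, as in \cite{ABR}.

\begin{lemma}\label{Lmp}
Let $q\in A\setminus\{0\}$, and suppose that $|q'|\le|q|$ for all $q'\in A$ near $q$. Then $\ell(q)>0$.
\end{lemma}

\begin{proof}
We may assume $q=|q|e_1$. Choose $0<r<|q|/4$ such that $q$ is the only point of $A\cap\bar B_r(q)$ with first coordinate at least $|q|$. Let $B=B_{rs}(sq)$, and let $\bar x$ maximize $x_1$ on $\cB\cap\bar B$. Then $\bar x/s\to q$.

For $|\lambda-\bar x_1|\le\sqrt s$, let $x^\lambda$ be the reflection of $x$ in the plane $\{x_1=\lambda\}$, and put
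\[
\Omega_\lambda=B\cap\{x_1>\lambda\},\qquad W_\lambda(x)=u(x^\lambda)-u(x).
\]
By \eqref{rate} and the decay of $V$, there is $c>0$ such that, with $\epsilon=e^{-cs}$ and $n$ large,
\[
|\mathcal L_\lambda W_\lambda|\le2\epsilon\ \mbox{ in }\Omega_\lambda,\qquad W_\lambda\ge-\epsilon\ \mbox{ on }\partial\Omega_\lambda .
\]
Here $\mathcal L_\lambda=-\Delta+1-c_\lambda$, where $c_\lambda$ is the difference quotient of $t^p$ between $u(x)$ and $u(x^\lambda)$. We have $0\le c_\lambda\le M$ with $M$ independent of $n$, and $c_\lambda\le pu^{p-1}$ wherever $W_\lambda<0$.

{\bf Step 1: a barrier.} Let $b_\lambda=2-e^{-\nu(x_1-\lambda)}$, with $\nu^2=e(2M+1)$. In $\Omega_\lambda$ we have $1\le b_\lambda\le2$. Also $\mathcal L_\lambda b_\lambda\ge\frac12$ at every point where $x_1\le\lambda+1/\nu$ or $c_\lambda\le\frac12$.

The function $\mu(\lambda)=\min_{\bar\Omega_\lambda}W_\lambda/b_\lambda$ is continuous. Suppose that $\mu(\lambda)\le-5\epsilon$. Then the minimum is attained at an interior point $x^*$, where the nonnegative function $W_\lambda-\mu(\lambda)b_\lambda$ vanishes. It follows that $\mathcal L_\lambda b_\lambda(x^*)\le\frac25$. Therefore
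\begin{equation}\label{touch}
x_1^*>\lambda+1/\nu\qquad\mbox{and}\qquad x^*\in\cB .
\end{equation}
In particular, $\mu(\lambda)>-5\epsilon$ for $\lambda\ge\bar x_1$.

{\bf Step 2: for large $n$ there is $\lambda$ with $\mu(\lambda)=-5\epsilon$.} Otherwise, along a subsequence, $W_\lambda\ge-10\epsilon$ for all admissible $\lambda$. A subsequence of $u(\bar x+\cdot)$ then converges to a bounded positive solution $U$ of $\Delta U-U+U^p=0$ with $\partial_1U\le0$. By \eqref{decay}, $U\to0$ as $x_1\to+\infty$. So $-\partial_1U$ is a positive solution of the linearized equation, and hence
\[
\int|\nabla\phi|^2+\phi^2\ge p\int U^{p-1}\phi^2\qquad\mbox{for all }\phi\in H^1(\R^N).
\]
Take $\phi=Ue^{-\theta|x|}$ with $\theta>0$. The equation for $U$ gives
\[
\int|\nabla\phi|^2+\phi^2=\int U^{p-1}\phi^2+\theta^2\int\phi^2 .
\]
Thus $(1-\theta^2)\int\phi^2\le\int U^{p-1}\phi^2\le\frac{\theta^2}{p-1}\int\phi^2$, which is false for small $\theta$.

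{\bf Step 3: approximate symmetry.} Take $\lambda$ from Step 2. The function $Y=W_\lambda+5\epsilon b_\lambda$ is nonnegative in $\Omega_\lambda$ and satisfies $|\mathcal L_\lambda Y|\le C\epsilon$. It vanishes at a point $x^*$ satisfying \eqref{touch}, and so $x^*/s\to q$. The Harnack inequality, applied along chains of balls of fixed radius, gives
\[
Y(x)\le\epsilon\,e^{C(1+|x-x^*|)}\qquad\mbox{for }x\in B_{rs/2}(sq),\quad x_1\ge\lambda+1/\nu .
\]
Hence there is $r'\in(0,r/2)$ such that $W_\lambda\to0$ uniformly on the set $B_{r's}(sq)\cap\{x_1\ge\lambda+1/\nu\}$.

Suppose that $q'\in A$ and $0<|q'-q|<r'$. Then $q'_1<|q|$. Choose $y\in\cB$ with $y/s\to q'$, and let $x=y^\lambda$. The limit of $x/s$ lies in $B_{r'}(q)$ and has first coordinate larger than $|q|$, so it is not in $A_0$. Thus $u(x)\to0$ and $W_\lambda(x)\ge u_*-o(1)$, a contradiction. Therefore $\ell(q)\ge r'$.
\end{proof}

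\subsection{The balance of forces}

Let $G$ be the fundamental solution of $-\Delta+1$. Its gradient is odd and integrable, and it points towards the origin. Also $|\nabla G(x)|=e^{-|x|+O(\log|x|)}$ for large $|x|$.

\begin{lemma}\label{Lforce}
Let $q\in A\setminus\{0\}$ with $\ell(q)>0$. Put
\[
m=\min\{\ell(q),\eta|q|\},\qquad\mathcal N=\{q'\in A:|q'-q|=m\}.
\]
For small $\epsilon>0$, let $E$ and $E'$ be the $\epsilon s$-neighborhoods of $sq$ and $s\mathcal N$. Then, for some $c>0$,
\begin{multline}\label{force}
\frac{\delta\eta}2\int_Eu^2e^{-\eta|x|}\frac x{|x|}\,dx\\
+\int_E\int_{E'}u^p(x)u^p(y)|\nabla G(x-y)|\frac{y-x}{|y-x|}\,dy\,dx=O(e^{-(m+c)s}).
\end{multline}
Moreover $\int_Eu^2e^{-\eta|x|}=e^{-\eta|q|s+o(s)}$. If $\mathcal N\ne\emptyset$, then
\[
\int_E\int_{E'}u^p(x)u^p(y)|\nabla G(x-y)|\,dy\,dx\ge e^{-ms-o(s)}.
\]
\end{lemma}

\begin{proof}
Let $g=u^p-\delta Vu$, so that $u=G*g$, and let $\Omega=B_{ms/2}(sq)$. Since $\nabla G$ is odd,
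\begin{equation}\label{ident}
\int_\Omega g\,\nabla u=\int_\Omega\int_{\R^N\setminus\Omega}g(x)g(y)\nabla G(x-y)\,dy\,dx .
\end{equation}
Call a term negligible if it is $O(e^{-(m+c)s})$ for some $c>0$. Every point of $A_0\setminus\{q\}$ is at distance at least $m$ from $q$. Hence $d(x)=|x-sq|+o(s)$ on $\bar\Omega$.

With $\mathbf n$ the outer normal, the left side of \eqref{ident} equals
\[
\int_{\partial\Omega}\Big(\frac{u^{p+1}}{p+1}-\frac\delta2Vu^2\Big)\mathbf n-\frac{\delta\eta}2\int_\Omega u^2e^{-\eta|x|}\frac x{|x|}.
\]
By \eqref{decay}, the boundary term is at most $e^{-(2+\gamma)ms/2+o(s)}$, which is negligible. In $\Omega$ we have
\[
u^2e^{-\eta|x|}\le e^{-\eta|q|s-(2-\eta)|x-sq|+o(s)}.
\]
So the integral over $\Omega\setminus E$ is negligible, and $\int_Eu^2e^{-\eta|x|}\le e^{-\eta|q|s+o(s)}$.

On the right side of \eqref{ident}, the region $|y-sq|\ge3ms$ is negligible because $g$ is bounded. Elsewhere write $x=s\xi$ and $y=s\zeta$. The integrand is at most $(1+|x-y|^{1-N})e^{-s\Theta+o(s)}$, where
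\[
\Theta(\xi,\zeta)=(1+\gamma)|\xi-q|+|\xi-\zeta|+(1+\gamma)\dist(\zeta,A_0).
\]
Let $q'$ be a point of $A_0$ nearest to $\zeta$. If $q'=q$, then $\Theta\ge(2+\gamma)|\zeta-q|\ge(1+\gamma/2)m$. If $q'\ne q$, then
\[
\Theta\ge|q-q'|+\gamma|\xi-q|+\gamma|\zeta-q'| .
\]
Since $|q|>m$, we conclude that $\Theta\ge m$, with equality only if $\xi=q$ and $\zeta\in\mathcal N$. By compactness, the contribution from outside $E\times E'$ is negligible.

On $E\cup E'$ we have $|V|\le e^{-cs}$. On $E\times E'$, the bound \eqref{rate} and the triangle inequality give $u(x)u(y)|\nabla G(x-y)|\le e^{-ms+o(s)}$. So replacing $g$ by $u^p$ on $E\times E'$ causes a negligible error. This proves \eqref{force}.

For the lower bounds, note that $\cB$ has points within distance $o(s)$ of $sq$, and of $sq'$ for any given $q'\in\mathcal N$. By the gradient bound, $u\ge u_*/2$ on balls of fixed radius about these points.
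\end{proof}

\begin{corollary}\label{Cout}
If $q\in A\setminus\{0\}$ and $\ell(q)<r<\eta|q|$, then there is $q'\in A$ with $|q'-q|<r$ and $|q'|>|q|$.
\end{corollary}

\begin{proof}
Suppose not. Then $\ell(q)>0$ by Lemma \ref{Lmp}. In Lemma \ref{Lforce} we have $m=\ell(q)<\eta|q|$ and $\mathcal N\ne\emptyset$. Every $q'\in\mathcal N$ has $|q'|\le|q|$, so $(q-q')\cdot q\ge m^2/2$. Take the scalar product of \eqref{force} with $-q$. For small $\epsilon$, the second term contributes at least $e^{-ms-o(s)}$, while the first term and the right side are $O(e^{-(m+c)s})$. This is a contradiction.
\end{proof}

\begin{lemma}\label{Lsep}
For $s_n=R_n$, every blow-down set satisfies $\ell(q)\ge\eta|q|$ for all $q\in A$.
\end{lemma}

\begin{proof}
Call $x\in\cB_n$ \emph{crowded} if some $y\in\cB_n$ satisfies $\frac\eta{20}|x|\le|x-y|\le\frac\eta2|x|$. Consider any scales $s_n\ge R_n$ such that no crowded point has $|x|>s_n$. We claim that
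\begin{equation}\label{claim}
\ell(q)\ge\eta|q|\qquad\mbox{for all }q\in A\mbox{ with }|q|\ge1 .
\end{equation}

First let $|q|>1$. No point of $A$ has distance from $q$ strictly between $\eta|q|/20$ and $\eta|q|/2$. Suppose that $A'=A\cap\bar B_{\eta|q|/20}(q)$ contains a point other than $q$, and let $\bar q$ be a point of $A'$ of largest norm. Then $\ell(\bar q)\le\eta|q|/10$. Corollary \ref{Cout} with $r=\eta|q|/5$ gives $q'\in A$ with $|q'|>|\bar q|$ and $|q'-q|<\eta|q|/4$. This point lies in $A'$, a contradiction. Hence $\ell(q)\ge\eta|q|/2$ whenever $|q|>1$.

Now suppose that $|q_0|\ge1$ and $\ell(q_0)<r<\eta|q_0|$. Repeated use of Corollary \ref{Cout} gives points $q_j\in A$ with strictly increasing norms and $\ell(q_j)<r$. For $j\ge1$ these points are $\eta/2$-separated and satisfy $|q_j|<2r/\eta$. This is impossible, and \eqref{claim} follows.

If crowded points existed for infinitely many $n$, we could take $s_n$ to be their largest norm. We would obtain $q\in A$ with $|q|=1$ and $\ell(q)\le\eta/2$, contrary to \eqref{claim}. So there are no crowded points for large $n$, and \eqref{claim} applies with $s_n=R_n$. For this choice, every point of $A$ has norm at least $1$.
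\end{proof}

\begin{proof}[Proof of Proposition \ref{Pempty}]
Take $s_n=R_n$. By Lemma \ref{Lsep}, the set $A\cap S^{N-1}=\{q_1,\dots,q_k\}$ is finite, and it is nonempty by the definition of $R_n$. In Lemma \ref{Lforce} with $q=q_i$ we have $m=\eta$. Every $q'\in\mathcal N$ lies on the sphere, since $\eta\ge\ell(q')\ge\eta|q'|$.

Let $\Gamma$ be the set of pairs $\{i,j\}$ with $|q_i-q_j|=\eta$, and let $E_i=B_{\epsilon s}(sq_i)$. Define
\[
\alpha_i^n=\frac{\delta\eta}2\int_{E_i}u^2e^{-\eta|x|},\qquad
\beta_{ij}^n=\frac1\eta\int_{E_i}\int_{E_j}u^p(x)u^p(y)|\nabla G(x-y)|
\]
for $\{i,j\}\in\Gamma$, and let $\beta^n_{ij}=0$ for all other pairs. The largest of these numbers is at least $e^{-\eta s-o(s)}$. Divide \eqref{force} by it, and let $n\to\infty$ and then $\epsilon\to0$ along subsequences. We obtain numbers $\alpha_i\ge0$ and $\beta_{ij}=\beta_{ji}\ge0$, not all zero, such that
\[
\alpha_iq_i+\sum_j\beta_{ij}(q_j-q_i)=0,\qquad i=1,\dots,k .
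\]
The $\beta_{ij}$ cannot all vanish, so we may normalize $\sum_\Gamma\beta_{ij}=1$. Then $(q,\beta)$ is a critical point of the function \eqref{stress}, with critical value $\eta^2$. This contradicts the choice of $\eta$.
\end{proof}

\subsection{Proof of Theorem \ref{T2}}

Suppose that there are $\delta_n\uparrow\delta^*$ for which \eqref{P} has two distinct solutions $u_n$ and $v_n$. By Proposition \ref{Pempty} and Lemma \ref{Lapr}, both sequences tend to zero uniformly on $\R^N$. Hence $u_n-v_n$ lies in the kernel of an operator
\[
-\Delta+1+\delta^*V-c_n,\qquad\|c_n\|_\infty\to0 .
\]
Zero is the lowest eigenvalue of $-\Delta+1+\delta^*V$, and it is simple and isolated. For large $n$, the second min-max value of the perturbed operator is therefore positive. So $u_n-v_n$ is a first eigenfunction of that operator and has a strict sign. On the other hand, the equations for $u_n$ and $v_n$ give
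\[
\int u_nv_n\big(u_n^{p-1}-v_n^{p-1}\big)=0,
\]
which is a contradiction. \qed

\end{document}
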